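\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\hh{{\widehat h}}
\def\ddc{\mathrm d\mathrm d^c}
\def\div{\operatorname{div}}
\def\abs#1{\left|{#1}\right|}
\def\norm#1{\left\|{#1}\right\|}
\let\eps\varepsilon
\let\bar\overline

\title[Dynamical Mahler measures]{Dynamical Mahler measures and Lehmer's problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\dots,f_n$ be rational functions of degree at least~$2$ over a number field, at most one of which is exceptional. They act on $(\P^1)^n$. We prove two kinds of results.

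1) A lower bound for the canonical height of a transverse subvariety, optimal in terms of the degrees of its equations. In particular, the dynamical Mahler measure of an irreducible polynomial involving at least two variables is either zero or larger than a positive constant.

2) Bounds, polynomial in the degree, in the dynamical Manin--Mumford and Bogomolov problems. A non-special curve of bidegree $(\delta_1,\delta_2)$, with $\delta_1,\delta_2\geq1$, has $\mathrm O(\delta_1\delta_2\log(\delta_1+\delta_2))$ preperiodic points. This is optimal up to the logarithm.

\medskip
\noindent\textsc{R\'esum\'e.}
Soient $f_1,\dots,f_n$ des fractions rationnelles de degr\'e au moins~$2$ sur un corps de nombres, dont au plus une est exceptionnelle. Nous minorons la hauteur canonique des sous-vari\'et\'es transverses de $(\P^1)^n$, de fa\c con optimale en les degr\'es de leurs \'equations. Nous en tirons des bornes polynomiales en le degr\'e pour les probl\`emes de Manin--Mumford et de Bogomolov dynamiques.
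\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $f_1,\dots,f_n\in K(z)$ be rational functions of degrees $q_1,\dots,q_n\geq 2$, acting coordinatewise on $X=(\P^1)^n$. Each $f_i$ endows $\mathcal O(1)$ with a canonical adelic metric~\cite{zhang}. We write $\bar L_i$ for this metrized line bundle and for its pull-back to~$X$, and $\hh_i$ for the associated height. For a multidegree $\delta=(\delta_1,\dots,\delta_n)$, we put
\[ \bar L_\delta=\sum_i\delta_i\bar L_i \quad\text{and}\quad \hh_\delta(x)=\sum_i\delta_i\hh_i(x_i). \]
Subvarieties are irreducible and defined over~$\bar K$. A subvariety $V$ of dimension~$r$ has a degree $(L_\delta^r|V)$ and a height $(\bar L_\delta^{r+1}|V)$. Heights are normalized so that they do not depend on a field of definition.

A nonzero polynomial $P\in\bar K[x_1,\dots,x_n]$ of multidegree~$\delta$ is a section of~$L_\delta$. Its \emph{dynamical Mahler measure} is
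\begin{equation}\label{eq.mahler}
 m(P)=(\bar L_1\cdots\bar L_n|\div P)
 =\sum_v n_v\int\log\norm P_v\,c_1(\bar L_1)_v\cdots c_1(\bar L_n)_v .
\end{equation}
Here $v$ runs over the places of a field of definition~$K'$, and $n_v=[K'_v:\Q_v]/[K':\Q]$. The second equality is a case of a formula of Chambert-Loir and Thuillier~\cite{clt}. If every $f_i$ is $z^2$, one recovers the usual logarithmic Mahler measure. Lehmer's problem asks whether $m(P)$ can be small without being zero. The effective Bogomolov problem asks, more generally, how small the height of a subvariety of given degree can be.

A rational function is \emph{exceptional} if it is conjugate to $z^{\pm q}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. \emph{We assume throughout that at most one of the $f_i$ is exceptional.} The letters $c$ and~$C$, with or without indices, denote positive constants which depend only on $f_1,\dots,f_n$.

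A curve in $\P^1\times\P^1$ is \emph{special} for $(f_i,f_j)$ if it dominates both factors and is preperiodic under $(f_i^a,f_j^b)$ for some $a,b\geq1$. A subvariety $V\subset X$ is \emph{transverse} if no coordinate is constant on~$V$ and no projection of~$V$ to two factors is a special curve.

\begin{theo}\label{theo.lehmer}
Let $P\in\bar K[x_1,\dots,x_n]$ be an irreducible polynomial which involves at least two variables. If $P$ involves exactly two variables and defines a special curve, then $m(P)=0$. In all other cases,
\[ m(P)\geq c. \]
\end{theo}

\begin{theo}\label{theo.bogomolov}
Let $\delta_1,\dots,\delta_n$ be positive integers, and let $V\subsetneq X$ be a transverse subvariety of dimension~$r$. Assume that $V$ is an irreducible component of the common zero set of a family of sections of~$L_\delta$. Then
\[ (\bar L_\delta^{r+1}|V)\geq c\,(L_\delta^r|V), \]
and the points $x\in V(\bar K)$ with $\hh_\delta(x)\leq c$ are not Zariski dense in~$V$.
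\end{theo}

We also bound the degree of the locus of small points. Put $\abs\delta=\delta_1+\dots+\delta_n$.

\begin{theo}\label{theo.points}
Let $Z\subset X$ be a transverse hypersurface of multidegree~$\delta$, with all $\delta_i\geq1$.
\begin{enumerate}\def\theenumi{\alph{enumi}}\def\labelenumi{\theenumi)}
\item The points $x\in Z(\bar K)$ with $\hh_\delta(x)\leq c$ lie on a divisor of multidegree~$N\delta$ which does not contain~$Z$, where $N\leq C\log\abs\delta$.
\item If $n=2$, there are at most $C\delta_1\delta_2\log\abs\delta$ such points.
\end{enumerate}
\end{theo}

Call a subvariety $W$ \emph{weakly special} if every minimal set of coordinates which is algebraically dependent on~$W$ is either one constant coordinate, or a pair which maps~$W$ onto a special curve. In the next statement, degrees are taken with respect to $L_1+\dots+L_n$.

\begin{coro}\label{coro.mm}
Let $V\subset X$ be a subvariety of dimension~$r$ and degree~$D$, and put $\Theta=C(D\log 2D)^{2^r}$. The points of~$V$ with $\sum_i\hh_i(x_i)\leq1/\Theta$ lie in a union of weakly special subvarieties of~$V$ whose degrees have sum at most~$\Theta$. The Zariski closure of the set of preperiodic points of~$V$ also has total degree at most~$\Theta$.
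\end{coro}

\bigskip

We add some remarks on these statements and on earlier work.

1) Suppose that the $f_i$ are monic polynomials with integer coefficients, with equilibrium measures~$\mu_i$, and that $P\in\Z[x_1,\dots,x_n]$ is primitive. The finite places do not contribute to~\eqref{eq.mahler}, and
\[ m(P)=\int\log\abs P\,\mathrm d\mu_1\cdots\mathrm d\mu_n. \]
This quantity was studied in one variable by Pineiro, Szpiro and Tucker~\cite{pst}. In several variables it was studied by Carter, Lal\'in, Manes, Miller and Mocz~\cite{clmmm}, who considered the case $m(P)=0$. Theorem~\ref{theo.lehmer} answers Lehmer's question for every~$P$ which is not a product of polynomials in one variable. It says nothing about the dynamical Lehmer conjecture in one variable.

\medskip

2) The dependence on~$\delta$ in Theorem~\ref{theo.bogomolov} cannot be improved. Indeed, let $V'$ be a component of the preimage of~$V$ under $(f_1^{k_1},\dots,f_n^{k_n})$. It is transverse, it is a component of a set cut out in multidegree $\delta'=(q_i^{k_i}\delta_i)_i$, and $\hh_{\delta'}$ is the pull-back of~$\hh_\delta$. In the same way, pulling back does not change~$m(P)$.

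Theorem~\ref{theo.points}\,b) is optimal up to the logarithm. Preperiodic points are Zariski dense, and a curve of bidegree~$\delta$ passes through $(\delta_1+1)(\delta_2+1)-1$ general points.

\medskip

3) The dynamical Manin--Mumford and Bogomolov conjectures for split maps were proved by Ghioca, Nguyen and Ye~\cite{gny1,gny2}; see also~\cite{msw}. Our proof recovers the description of the curves of height zero, which is due to them. Versions which are uniform in algebraic families were obtained in~\cite{dky,ms,dm1}; see~\cite{dm2,gt} for recent work in this direction. In such a family the degree of the subvariety is bounded. Here the maps are fixed and the degree is arbitrary. For non-exceptional maps, we know of no earlier bound which is polynomial in the degree, either for the height or for the number of preperiodic points.

\medskip

4) For tori, the analogous lower bounds were obtained, up to logarithmic factors, by Amoroso and David~\cite{ad} and by Amoroso and Viada~\cite{av}. For abelian varieties, see~\cite{dp,galateau}. The bound for torsion points on plane curves which corresponds to Theorem~\ref{theo.points}\,b) is due to Beukers and Smyth~\cite{bs}. These proofs use the group law, which has no counterpart here.

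\medskip

5) The results have two limitations. Our constants come from a limit argument, and we do not compute them. Moreover, in codimension at least~$2$, Theorem~\ref{theo.bogomolov} involves equations which cut out~$V$. The bounds of~\cite{ad,av} involve only the least degree of a hypersurface containing~$V$, and we do not prove this stronger form.

Some hypothesis on the maps is necessary. If $f_1=f_2=z^2$, the polynomial $x_1x_2-2^{1/k}$ has measure $(\log2)/k$.

\bigskip

All these results come from an inequality between the height of a curve and its genus.

\begin{theo}\label{theo.genus}
Let $R$ be a smooth projective connected curve of genus~$g$ over~$\bar K$. Let $x_1,x_2$ be non-constant rational functions on~$R$, of degrees $d_1,d_2$, and put $m=(x_1^*\bar L_1\cdot x_2^*\bar L_2|R)$. Then $m=0$ if and only if the image of~$R$ in $\P^1\times\P^1$ is special. Otherwise,
\[ m\geq c\,\frac{d_1d_2}{g+d_1+d_2}. \]
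\end{theo}

To prove it, we study the slope $\mathrm dx_2/\mathrm dx_1$. After composing with iterates of $f_1$ and~$f_2$, we may assume that $d_1$ and~$d_2$ are comparable and larger than~$g$. If $m/d_1$ is small, an estimate of Dirichlet integrals shows that the slope stays away from $0$ and~$\infty$ on most of the curve. This remains true after many further iterations. On the other hand, curves of small height equidistribute, so that $x_1$ and~$x_2$ behave like independent random variables. Under iteration, the logarithm of the slope then performs a random walk, which is non-degenerate by a theorem of Zdunik. These two facts are incompatible.

The use of energy to bound heights from below goes back to~\cite{frl} and plays a central role in~\cite{dky}. A comparison of two rates of expansion along a curve of height zero appears in the work of Dujardin and Favre on H\'enon maps~\cite{df}.

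Section~\ref{sec.reminders} collects the facts that we need on heights and measures. The estimate for the slope is established in Section~\ref{sec.slope}, and Theorem~\ref{theo.genus} is proved in Section~\ref{sec.curves}. In Section~\ref{sec.subvar} we deduce Theorems \ref{theo.lehmer} and~\ref{theo.bogomolov} by slicing. The last section is devoted to small points.

\section{Reminders on canonical heights and equilibrium measures}
\label{sec.reminders}

We fix an embedding of~$K$ into~$\C$.

\subsection*{Canonical metrics}
Choose a homogeneous lift $F_i$ of~$f_i$ over~$K$, and put
\[ G_{i,v}(z)=\lim_{k\to\infty}q_i^{-k}\log\norm{F_i^k(z,1)}_v. \]
Then $\hh_i=\sum_vn_vG_{i,v}$. A polynomial $Q$, viewed as a section of~$L_\delta$, has norm
\[ \norm Q_v(x)=\abs{Q(x)}_v\exp\Big(-\sum_i\delta_iG_{i,v}(x_i)\Big). \]
These metrics are semipositive, and $f_i^*\bar L_i=q_i\bar L_i$ on~$\P^1$.

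There is a finite set~$S$ of places of~$K$, containing the archimedean ones, such that $G_{i,v}=\log^+\abs{\cdot}_v$ when $v$ does not lie above~$S$. Above~$S$, these functions are H\"older continuous~\cite[\S6]{frl}: for some $\kappa\in(0,1]$,
\begin{equation}\label{eq.holder}
 \abs{G_{i,v}(z)-G_{i,v}(z')}\leq C\abs{z-z'}_v^\kappa\qquad\text{if }\abs{z-z'}_v\leq1.
\end{equation}

\subsection*{Intersection numbers}
Let $W$ be an effective cycle of dimension~$s\geq1$ on~$X$, and let $\bar M_1,\dots,\bar M_s$ be non-negative linear combinations of the~$\bar L_i$. Let $Q$ be a section of~$L_\delta$ which vanishes on no component of~$W$. By \cite[Th\'eor\`emes 1.4 and~4.1]{clt},
\begin{multline}\label{eq.induction}
 (\bar L_\delta\bar M_1\cdots\bar M_s|W)=(\bar M_1\cdots\bar M_s|W\cdot\div Q)\\
 -\sum_vn_v\int_{W_v}\log\norm Q_v\,c_1(\bar M_1)_v\cdots c_1(\bar M_s)_v .
\end{multline}
The measures in this formula are positive, of mass $(M_1\cdots M_s|W)$.

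\begin{lemm}\label{lemm.slice}
Fix an index~$j$ and a real number~$\lambda$. Assume that
\[ (\bar M_1\cdots\bar M_s|W\cdot\{x_j=z\})\geq\lambda \]
for all but finitely many $z\in\P^1(\bar K)$. Then $(\bar L_j\bar M_1\cdots\bar M_s|W)\geq\lambda$.
\end{lemm}

\begin{proof}
Include among the excluded values of~$z$ those for which $\{x_j=z\}$ contains a component of~$W$. The forward orbits of the excluded values lie in a single number field, so we can choose $z_0\in\bar K$ outside them. Let $Q_k$ be the pull-back under $f_j^k$ of the section $x_j-z_0$. It is a section of $q_j^kL_j$ whose supremum norms do not depend on~$k$. Formula~\eqref{eq.induction} gives
\[ q_j^k(\bar L_j\bar M_1\cdots\bar M_s|W)\geq q_j^k\lambda-\mathrm O(1). \]
Divide by $q_j^k$ and let $k$ tend to infinity.
\end{proof}

Points have non-negative height. By the lemma and induction on the dimension, all the arithmetic intersection numbers above are non-negative. Pulling back by~$f_i$ on the $i$th factor shows that $(\bar L_i^2|\P^1)=0$ and $(\bar L_i\bar L_1\cdots\bar L_n|X)=0$. Hence \eqref{eq.induction} implies~\eqref{eq.mahler}. The function $m$ is additive on products, and
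\begin{equation}\label{eq.sup}
 0\leq m(Q)\leq\sum_vn_v\log\sup\norm Q_v .
\end{equation}

\subsection*{Parametrized curves}
A \emph{parametrized curve} is a triple $(R,x_1,x_2)$ as in Theorem~\ref{theo.genus}. We denote it by~$R$. Besides $g$, $d_1$, $d_2$ and~$m$, we attach to it the integers
\[ d=\min(d_1,d_2)\quad\text{and}\quad\chi=g+d_1+d_2. \]
The ratio $m/d_1d_2$ does not change when each $x_i$ is replaced by $f_i^{k_i}\circ x_i$.

A curve $\Gamma\subset\P^1\times\P^1$ which dominates both factors is parametrized by its normalization. Suppose that $\Gamma$ is the image of~$R$, and that $R\to\Gamma$ has degree~$e$. Then $d_i(R)=e\,d_i(\Gamma)$ and $m(R)=e\,m(\Gamma)$. By Hurwitz's formula, $g(\Gamma)\leq g(R)/e+1$. Hence
\begin{equation}\label{eq.image}
 \frac{m(\Gamma)}{d(\Gamma)}=\frac{m(R)}{d(R)}\quad\text{and}\quad
 \frac{\chi(\Gamma)}{d(\Gamma)}\leq\frac{\chi(R)}{d(R)}+1.
\end{equation}

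\subsection*{Energy}
We normalize $\mathrm d^c$ so that $\ddc\log\abs z^2$ is the Dirac mass at~$0$. For a real function $\psi$ of class $W^{1,2}$ on a compact Riemann surface, put $\mathcal D(\psi)=\int\mathrm d\psi\wedge\mathrm d^c\psi$. If $\psi$ is smooth and $u\in W^{1,2}$, then
\begin{equation}\label{eq.cs}
 \abs{\int\psi\,\ddc u}\leq\mathcal D(\psi)^{1/2}\mathcal D(u)^{1/2}.
\end{equation}

Let $\omega=\ddc\log(1+\abs z^2)$ be the Fubini--Study form, and let $\mu_i=c_1(\bar L_i)$ be the equilibrium measure of~$f_i$ on~$\P^1(\C)$. This probability measure has no atom, and $f_i^*\mu_i=q_i\mu_i$. We can write $\mu_i=\omega+\ddc u_i$, where $u_i$ is continuous and $\omega$-subharmonic, hence of class~$W^{1,2}$. Put $\gamma=\max_i\mathcal D(u_i)$.

On a parametrized curve over~$\C$, consider the probability measures $\nu_i=x_i^*\mu_i/d_i$. The equation $\ddc u=\nu_1-\nu_2$ has a continuous solution of class~$W^{1,2}$. We call $\mathcal E=\mathcal D(u)$ the \emph{energy} of the curve. Neither $\nu_i$ nor~$\mathcal E$ changes when $x_i$ is replaced by $f_i^{k_i}\circ x_i$.

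Let $R$ be a parametrized curve defined over a finite extension $K'$ of~$K$. Each $K$-embedding of~$K'$ into~$\C$ gives a complex curve. We write $\langle\,\cdot\,\rangle$ for the mean over these embeddings.

\begin{lemm}\label{lemm.hodge}
One has $\langle\mathcal E\rangle\leq4[K:\Q]\,m/d_1d_2$.
\end{lemm}

\begin{proof}
The adelic $\Q$-line bundle $\bar N=x_1^*\bar L_1/d_1-x_2^*\bar L_2/d_2$ has degree zero, and $(\bar N^2|R)=-2m/d_1d_2$. For every embedding $\sigma\colon K'\to\C$, write its curvature as $\ddc u_\sigma$. Let $\bar N'$ be obtained from~$\bar N$ by making the archimedean metrics flat. Then
\[ (\bar N^2|R)=(\bar N'^2|R)-\frac1{2[K':\Q]}\sum_\sigma\mathcal D(u_\sigma). \]
The Hodge index theorem of Faltings and Hriljac, in its adelic form~\cite{yz}, gives $(\bar N'^2|R)\leq0$. Keeping only the $K$-embeddings in the sum, we obtain the lemma.
\end{proof}

\subsection*{Equidistribution}
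We use the following case of the equidistribution theorem for subvarieties of Autissier and Yuan \cite{autissier,yuan}; see also \cite[\S7]{clt}. It is applied to $\bar L_1+\bar L_2$, for which $\P^1\times\P^1$ has height zero and all points have non-negative height.

\begin{theo}\label{theo.equi}
Consider a sequence of pairwise distinct curves in $\P^1\times\P^1$, dominating both factors, along which $m/(d_1+d_2)$ tends to~$0$. Then the probability measures
\[ \Big\langle(x_1,x_2)_*\frac{d_1\nu_1+d_2\nu_2}{d_1+d_2}\Big\rangle \]
converge weakly to $\mu_1\otimes\mu_2$.
\end{theo}

\subsection*{Derivatives of iterates}
Put $J_{i,k}=(f_i^k)^*\omega/\omega$. This continuous function on~$\P^1(\C)$ is the square of the spherical derivative of~$f_i^k$.

\begin{prop}\label{prop.zdunik}
Assume that $f_1$ is not exceptional. Then, for every $T>0$,
\[ \lim_{k\to\infty}\ \sup_{t\in\R}\ \mu_1\big(\abs{\log J_{1,k}-t}\leq T\big)=0. \]
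\end{prop}

\begin{proof}
The functions $\log J_{1,k}$ are the Birkhoff sums of $\log J_{1,1}$. They satisfy the central limit theorem with respect to~$\mu_1$. The variance is positive unless $\log J_{1,1}$ is cohomologous to a constant in $L^2(\mu_1)$. This is due to Przytycki, Urba\'nski and Zdunik~\cite{puz}; see also~\cite{dns}. Zdunik~\cite{zdunik} proved that this cohomological equation forces $f_1$ to be postcritically finite with parabolic orbifold, that is, exceptional.

After centring and division by~$\sqrt k$, the distribution functions therefore converge to that of a non-degenerate Gaussian law. The limit is continuous, so the convergence is uniform. The intervals under consideration now have length $2T/\sqrt k$, and the proposition follows.
\end{proof}

\section{The slope of a curve}
\label{sec.slope}

In this section, $R$ is a parametrized curve over~$\C$. Put $\omega_i=x_i^*\omega$ and
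\[ \ell=\log(\omega_2/\omega_1). \]
The function $\ell$ is smooth outside a finite set. At each point of this set, it has a logarithmic singularity and tends to $+\infty$ or to~$-\infty$.

\begin{prop}\label{prop.slope}
Assume that $\chi\leq Bd$. Then, for every $T>0$,
\[ \nu_1\big(\abs\ell\geq2T\big)\leq2Be^{-T}+8\sqrt{B\gamma/T}+4\sqrt{\chi\mathcal E/T}. \]
\end{prop}

\begin{proof}
Let $D_i$ be the ramification divisor of~$x_i$. It has degree $2g-2+2d_i$. In a local coordinate, the density of~$\omega_i$ is proportional to $\abs{x_i'}^2(1+\abs{x_i}^2)^{-2}$. Hence
\[ \ddc\ell=[D_2]-[D_1]-2\omega_2+2\omega_1 . \]
This measure has total variation at most~$4\chi$.

Choose a smooth function $\theta\colon\R\to[0,1]$ which equals $0$ on $(-\infty,T]$ and $1$ on $[2T,+\infty)$, with $\abs{\theta'}\leq2/T$. Put $\Psi(t)=\int_{-\infty}^t\theta'^2$, so that $0\leq\Psi\leq4/T$. The functions $\psi_+=\theta(\ell)$ and $\Psi(\ell)$ are constant near each singularity of~$\ell$, so they are smooth on~$R$. By Stokes's formula,
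\[ \mathcal D(\psi_+)=\int\Psi'(\ell)\,\mathrm d\ell\wedge\mathrm d^c\ell=-\int\Psi(\ell)\,\ddc\ell\leq\frac{16\chi}T. \]
The same bound holds for $\psi_-=\theta(-\ell)$.

On the support of~$\psi_+$ we have $\omega_1\leq e^{-T}\omega_2$, so $\int\psi_+\omega_1\leq e^{-T}d_2$. Moreover $d_1\nu_1=\omega_1+\ddc(u_1\circ x_1)$, and $\mathcal D(u_1\circ x_1)=d_1\mathcal D(u_1)$. Inequality~\eqref{eq.cs} gives
\[ \int\psi_+\,\mathrm d\nu_1\leq e^{-T}\frac{d_2}{d_1}+\frac1{d_1}\sqrt{\frac{16\chi}T\,d_1\gamma}\leq Be^{-T}+4\sqrt{B\gamma/T}. \]
By symmetry, the last expression also bounds $\int\psi_-\,\mathrm d\nu_2$. A second application of~\eqref{eq.cs} gives
\[ \int\psi_-\,\mathrm d\nu_1\leq\int\psi_-\,\mathrm d\nu_2+4\sqrt{\chi\mathcal E/T}. \]
Since $\psi_++\psi_-=1$ where $\abs\ell\geq2T$, the proposition follows.
\end{proof}

\section{Proof of the genus inequality}
\label{sec.curves}

For $k\geq0$, let $l(k)$ be the least integer such that $q_2^{l(k)}\geq q_1^k$. Given a parametrized curve~$R$, put
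\[ R_k=(R,\ f_1^k\circ x_1,\ f_2^{l(k)}\circ x_2). \]
Then
\begin{equation}\label{eq.Rk}
 \chi(R_k)\leq q_2q_1^k\,\chi(R)\quad\text{and}\quad d(R_k)\geq q_1^k\,d(R).
\end{equation}

\begin{prop}\label{prop.finite}
For every $B\geq1$, there is $\eps>0$ with the following property. Only finitely many curves in $\P^1\times\P^1$ dominate both factors and satisfy
\[ \chi\leq Bd\quad\text{and}\quad m\leq\eps d. \]
\end{prop}

\begin{proof}
The statement is symmetric, so we may assume that $f_1$ is not exceptional. If it fails, there is a sequence of pairwise distinct curves with $\chi\leq Bd$ and $m/d\to0$. In what follows, $R$ denotes the normalization of a term of this sequence, and limits are taken along the sequence. By Lemma~\ref{lemm.hodge},
\[ \chi\langle\mathcal E\rangle\leq4B[K:\Q]\,m/d\longrightarrow0. \]

Choose $T$ such that
\[ 2q_2Be^{-T}+8\sqrt{q_2B\gamma/T}\leq1/4, \]
and fix an integer $k\geq0$. Let $\ell_k$ be the function of Section~\ref{sec.slope} attached to~$R_k$. The curves $R_k$ and~$R$ have the same measure~$\nu_1$ and the same energy. By~\eqref{eq.Rk} and Proposition~\ref{prop.slope},
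\[ \big\langle\nu_1(\abs{\ell_k}\geq2T)\big\rangle\leq\frac14+4\sqrt{q_2q_1^k\,\chi\langle\mathcal E\rangle/T}=\frac14+\mathrm o(1). \]
We use this bound for both $0$ and~$k$, and obtain
\begin{equation}\label{eq.half}
 \liminf\ \big\langle\nu_1(\abs{\ell_0}<2T\text{ and }\abs{\ell_k}<2T)\big\rangle\geq\frac12 .
\end{equation}

Outside a finite subset of the curve, which is negligible for~$\nu_1$, the chain rule gives
\[ \ell_k-\ell_0=\log J_{2,l(k)}(x_2)-\log J_{1,k}(x_1). \]
So, up to a negligible set, $(x_1,x_2)$ maps the set appearing in~\eqref{eq.half} into
\[ \Omega_k=\big\{(z_1,z_2)\ :\ e^{-4T}J_{1,k}(z_1)\leq J_{2,l(k)}(z_2)\leq e^{4T}J_{1,k}(z_1)\big\}. \]
This is a closed subset of $\P^1(\C)^2$ which does not depend on the curve. We also have $d_1/(d_1+d_2)\geq1/B$. Theorem~\ref{theo.equi} and~\eqref{eq.half} therefore imply that
\[ (\mu_1\otimes\mu_2)(\Omega_k)\geq\frac1{2B}. \]

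This holds for every~$k$, with the same~$T$. On the other hand, $J_{2,l(k)}$ is positive $\mu_2$-almost everywhere. By Fubini's theorem,
\[ (\mu_1\otimes\mu_2)(\Omega_k)\leq\sup_{t\in\R}\ \mu_1\big(\abs{\log J_{1,k}-t}\leq4T\big). \]
The right-hand side tends to~$0$ as $k\to\infty$, by Proposition~\ref{prop.zdunik}. This is a contradiction.
\end{proof}

A curve of bounded bidegree has bounded genus, so we obtain the following consequence.

\begin{coro}\label{coro.finite}
Among the curves of a given bidegree which dominate both factors, only finitely many satisfy $m=0$.
\end{coro}

\begin{proof}[Proof of Theorem~\ref{theo.genus}]
Assume first that $m>0$. Put $q=\max(q_1,q_2)$, and let $\eps$ be given by Proposition~\ref{prop.finite} for $B=4q$. After decreasing~$\eps$, we may assume that all the finitely many curves in that proposition have $m=0$.

Let $k_i$ be the least integer such that $d_i'=q_i^{k_i}d_i\geq\chi$. Then $\chi\leq d_i'\leq q\chi$. The parametrized curve $R'=(R,f_1^{k_1}\circ x_1,f_2^{k_2}\circ x_2)$ satisfies $\chi(R')\leq3q\,d(R')$ and $m(R')>0$. By~\eqref{eq.image}, its image satisfies $\chi\leq4qd$. Hence $m(R')>\eps\,d(R')$, and
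\[ \frac m{d_1d_2}=\frac{m(R')}{d_1'd_2'}>\frac\eps{\max(d_1',d_2')}\geq\frac\eps{q\chi}. \]
This is the required inequality.

Assume next that $m=0$, and let $\Gamma_k$ be the image of~$R_k$. We have $m(\Gamma_k)=0$. By \eqref{eq.image} and~\eqref{eq.Rk}, the ratios $\chi(\Gamma_k)/d(\Gamma_k)$ are bounded. So the $\Gamma_k$ form a finite set, by Proposition~\ref{prop.finite}. Choose $k<k'$ with $l(k)<l(k')$ and $\Gamma_k=\Gamma_{k'}$. Then $\Gamma_k$ is invariant under
\[ \Phi=\big(f_1^{k'-k},f_2^{l(k')-l(k)}\big). \]
The map $(f_1^k,f_2^{l(k)})$ is finite and commutes with~$\Phi$, so it sends every $\Phi^j(\Gamma_0)$ onto~$\Gamma_k$. There are therefore only finitely many curves $\Phi^j(\Gamma_0)$, and $\Gamma_0$ is special.

Conversely, assume that the image of~$R$ is special. To show that $m=0$, we may replace it by a curve~$\Gamma$ which is invariant under some $\Phi=(f_1^a,f_2^b)$ with $a,b\geq1$. Comparing the degrees of the first projection shows that $\Phi\colon\Gamma\to\Gamma$ has degree~$q_1^a$. The projection formula then gives $q_1^aq_2^b\,m(\Gamma)=q_1^a\,m(\Gamma)$, so $m(\Gamma)=0$.
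\end{proof}

\section{Heights of subvarieties}
\label{sec.subvar}

Theorem~\ref{theo.genus} applies to every pair $(f_a,f_b)$ with $a\neq b$. We shall apply it to the curves obtained by fixing some coordinates on~$V$. To bound their genus, we use a standard consequence of Nadel's vanishing theorem.

\begin{lemm}\label{lemm.nadel}
Let $L$ be an ample line bundle on $Y=(\P^1)^s$, with $s\geq1$. The isolated points of the common zero set of a family of sections of~$L$ impose independent conditions on $H^0(Y,(s+1)L)$.
\end{lemm}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf generated by the sections; we may assume that it is nonzero. Let $\mathcal J$ be the multiplier ideal of~$\mathfrak a^s$. It is trivial outside the zero set of~$\mathfrak a$. At a zero of~$\mathfrak a$ with maximal ideal~$\mathfrak m$, it is contained in the multiplier ideal of~$\mathfrak m^s$, which is~$\mathfrak m$. Hence each isolated zero of~$\mathfrak a$ supports a connected component of the scheme defined by~$\mathcal J$.

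By Nadel's theorem \cite[\S9.4]{lazarsfeld}, $H^1(Y,\mathcal J\otimes(K_Y+(s+1)L))=0$. So the isolated zeros impose independent conditions on $K_Y+(s+1)L$. It remains to multiply by a section of $-K_Y$ which vanishes at none of them.
\end{proof}

For $J\subset\{1,\dots,n\}$, we write $\bar L_J$ for the intersection product of the $\bar L_j$ with $j\in J$.

\begin{prop}\label{prop.mixed}
Let $V$ and~$\delta$ be as in Theorem~\ref{theo.bogomolov}. For every set~$J$ of $r$ indices,
\[ \sum_{b\notin J}\delta_b\,(\bar L_J\bar L_b|V)\geq c\,(L_J|V). \]
\end{prop}

\begin{proof}
We may assume that $(L_J|V)>0$, so that $(x_j)_{j\in J}$ is a transcendence basis of $\bar K(V)$. Choose $b_0\notin J$ and write $\mathrm dx_{b_0}=\sum_{j\in J}w_j\,\mathrm dx_j$. Since $x_{b_0}$ is not constant, there is $a\in J$ with $w_a\neq0$. Put $J'=J\setminus\{a\}$. For $z\in(\P^1)^{J'}(\bar K)$, let $V_z$ be the fibre of~$V$ over~$z$.

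\medskip
\emph{The general fibre.} ---
The components of a general fibre~$V_z$ are curves of bounded degree. Their projections to pairs of factors thus have bounded bidegree. By Corollary~\ref{coro.finite}, only finitely many special curves can occur among these projections. As $V$ is transverse, it is not contained in the preimage of any of them.

We can therefore choose a dense open subset $V^\circ$ of~$V$ with the following properties:
\begin{itemize}
\item it avoids these preimages;
\item it avoids the other components of the zero set of the given sections;
\item it is \'etale over $(\P^1)^J$, all coordinates are finite on it, and $w_a$ is invertible on it.
\end{itemize}
We have $\dim(V\setminus V^\circ)\leq r-1=\abs{J'}$. Hence, for $z$ in a dense open set~$U$, the fibre $V_z$ is a curve and all its components meet~$V^\circ$. In particular, they have multiplicity one.

Let $z\in U$, let $R$ be the normalization of a component of~$V_z$, and let $d_j$ be the degree of~$x_j$ on~$R$. Then $d_a>0$ and $d_{b_0}>0$. Choose $b\notin J$ such that $\delta_bd_b$ is maximal. The triple $(R,x_a,x_b)$ is a parametrized curve, and its image is not special.

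\medskip
\emph{The genus of~$R$.} ---
Put $s=n-r$ and $M=(s+1)\sum_{j\notin J}\delta_jx_j^*\mathcal O(1)$. A general fibre of $x_a\colon R\to\P^1$ consists of $d_a$ distinct points of~$V^\circ$ which have the same coordinates $x_j$ for $j\in J$. When these coordinates are fixed, the points become isolated zeros in $(\P^1)^s$ of the given sections. By Lemma~\ref{lemm.nadel}, they impose independent conditions on $H^0(R,M)$.

In other words, the vector bundle $(x_a)_*M$, of rank~$d_a$ on~$\P^1$, is generically generated by its global sections. Its degree is therefore non-negative. By the Riemann--Roch theorem, this degree equals $\deg M+1-g-d_a$. Since $\deg M\leq n^2\delta_bd_b$, we get
\[ g+d_a+d_b\leq(n^2+2)\,\delta_bd_b. \]

\medskip
\emph{Conclusion.} ---
Theorem~\ref{theo.genus} now gives $\delta_b(\bar L_a\bar L_b|R)\geq c\,d_a$. Put $\bar N=\sum_{j\notin J}\delta_j\bar L_j$ and sum over the components of~$V_z$. For every $z\in U$, we obtain
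\[ (\bar L_a\bar N|V_z)\geq c\,(L_a|V_z)=c\,(L_J|V). \]
We apply Lemma~\ref{lemm.slice} once for each index in~$J'$. This yields $(\bar L_J\bar N|V)\geq c\,(L_J|V)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.bogomolov}]
Put $\delta^J=\prod_{j\in J}\delta_j$. All mixed intersection numbers are non-negative. Hence, by Proposition~\ref{prop.mixed},
\[ (\bar L_\delta^{r+1}|V)\geq r!\sum_{\abs J=r}\delta^J(\bar L_J\bar L_\delta|V)
 \geq c\,r!\sum_{\abs J=r}\delta^J(L_J|V)=c\,(L_\delta^r|V). \]
By Zhang's inequality~\cite[Theorem~1.10]{zhang}, the essential minimum of $\hh_\delta$ on~$V$ is at least $(\bar L_\delta^{r+1}|V)/(r+1)(L_\delta^r|V)$. The second assertion follows, after $c$ is replaced by $c/(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.lehmer}]
The case of a special curve is part of Theorem~\ref{theo.genus}. In the other cases, discard the variables which do not occur in~$P$. This does not change~$m(P)$. The hypersurface $V=\div P$ is then transverse, and its multidegree~$\delta$ has positive entries. For $J=\{1,\dots,n-1\}$, we have $(L_J|V)=\delta_n$. Proposition~\ref{prop.mixed} thus reads $\delta_n\,m(P)\geq c\,\delta_n$.
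\end{proof}

\section{The locus of small points}
\label{sec.points}

We use an auxiliary polynomial which vanishes to high order at small points, as is done for tori in~\cite{ad,av}. A multiplier ideal then removes the multiplicities.

\begin{lemm}\label{lemm.basis}
Fix a multidegree~$\delta$ with positive entries. As $t\to\infty$, the space $H^0(X,tL_\delta)$ has a basis $(s_j)$ over~$K$ such that
\[ \sum_vn_v\log\max_j\,\sup\norm{s_j}_v\leq\mathrm O(\sqrt t). \]
\end{lemm}

\begin{proof}
By taking products, it suffices to treat binary forms of large degree~$N$ and a single map~$f_i$. Choose $k$ with $\sqrt N/q_i<q_i^k\leq\sqrt N$, and write $N=aq_i^k+b$ with $q_i^k\leq b<2q_i^k$.

The two components $U_0,U_1$ of~$F_i^k$ are coprime forms of degree~$q_i^k$. So they generate all forms of degree at least $2q_i^k-1$. The forms of degree~$N$ are therefore spanned by the products of $U_0^jU_1^{a-j}$ with monomials of degree~$b$. Each of these is a product of $a+b=\mathrm O(\sqrt N)$ factors. Every factor has the same supremum norms as one of the two homogeneous coordinates.
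\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.points}]
Let $P$ be an equation of~$Z$, and put $L=L_\delta$. By Theorem~\ref{theo.lehmer}, $m(P)\geq c_0$. Let $\eta>0$ and an integer $A\geq4$ be parameters, to be chosen below. Let $\Sigma$ be a finite set of smooth points of~$Z$, with finite coordinates, at which $\hh_\delta\leq\eta$.

\medskip
\emph{The auxiliary polynomial.} ---
Let $t$ tend to infinity. Put $E=H^0(X,AtL)$, and let $E'\subset E$ be the space of sections which vanish to order at least~$2t$ on~$\Sigma$. It contains $P^{2t}H^0(X,(A-2)tL)$. Hence, for large~$t$,
\begin{equation}\label{eq.rank}
 \frac{\dim E-\dim E'}{\dim E'}\leq\Big(\frac A{A-2}\Big)^n-1+\mathrm o(1)\leq\frac CA .
\end{equation}

Take the basis $(s_j)$ of~$E$ given by Lemma~\ref{lemm.basis}. The equations of~$E'$ have coefficient vectors $(\partial^\alpha s_j(z)/\alpha!)_j$, where $z\in\Sigma$ and $\abs\alpha<2t$. We estimate them by Cauchy's inequality on a polydisc centred at~$z$. Above~$S$, we take the radius $(A\abs\delta)^{-1/\kappa}$. By~\eqref{eq.holder}, the function $At\sum_i\delta_iG_{i,v}$ then varies by at most~$Ct$ on the polydisc. At the other places we take the radius~$1$, and this function is constant on the polydisc. Summing over all places, we find that each coefficient vector has Weil height at most
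\[ At\eta+Ct\log(A\abs\delta)+\mathrm o(t). \]

We apply Siegel's lemma~\cite{bv} over a number field containing the coordinates of~$\Sigma$. This field does not depend on~$t$, and $\log\dim E=\mathrm o(t)$. By \eqref{eq.rank} and~\eqref{eq.sup}, we obtain a nonzero $Q\in E'$ with
\[ m(Q)\leq C_1\Big(\eta+\frac{\log(A\abs\delta)}A\Big)t+\mathrm o(t). \]

Now take $\eta=c_0/3C_1$. Choose $A\leq C\log\abs\delta$ such that $C_1\log(A\abs\delta)/A\leq c_0/3$. For large~$t$, we then have $m(Q)<t\,m(P)$. Write $Q=P^jQ'$, where $P$ does not divide~$Q'$. Since $m$ is additive and non-negative, $j<t$. The points of~$\Sigma$ are smooth on~$Z$, so $Q'$ vanishes to order at least~$t$ on~$\Sigma$.

\medskip
\emph{Removing the multiplicities.} ---
Let $\mathcal J$ be the multiplier ideal of the $\Q$-divisor $\Delta=\frac nt\div Q'$. It is trivial at the generic point of~$Z$. It vanishes on~$\Sigma$, where $\Delta$ has multiplicity at least~$n$. The class $(nA+1)L-\Delta$ is ample and $L$ is very ample. So $\mathcal J\otimes(K_X+(nA+n+1)L)$ is globally generated \cite[\S\S9.3--9.4]{lazarsfeld}. Since $-K_X$ is globally generated too, some section of $(nA+n+1)L$ vanishes on~$\Sigma$ but not on~$Z$.

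The integer $A$ does not depend on~$\Sigma$, and $H^0(X,(nA+n+1)L)$ is finite-dimensional. The same conclusion therefore holds for the set of all smooth points of~$Z$ with finite coordinates and $\hh_\delta\leq\eta$. To cover the remaining points, multiply by two sections of~$L$: a nonzero partial derivative of~$P$, and the constant polynomial~$1$, which vanishes at infinity. This proves~a), with $N=nA+n+3$.

When $n=2$, the divisor obtained meets~$Z$ in at most $N(L^2|X)=2N\delta_1\delta_2$ points. This proves~b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro.mm}]
Let $W$ be a subvariety which is not weakly special. There is a minimal dependent set~$I$ of coordinates such that the projection of~$W$ to $(\P^1)^I$ is a transverse hypersurface. Let $(\delta_i)_{i\in I}$ be its multidegree. If we complete $I\setminus\{i\}$ to a transcendence basis~$J$, we see that
\[ 1\leq\delta_i\leq(L_J|W)\leq\deg W. \]
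Apply Theorem~\ref{theo.points} to this hypersurface, and then B\'ezout's theorem. The points of~$W$ with $\sum_i\hh_i\leq c/\deg W$ lie in a union of subvarieties of codimension one in~$W$, of total degree at most $C(\deg W)^2\log(2\deg W)$.

Start from the family $\{V\}$. At each step, replace in this way every member which is not weakly special. After $k$ steps, the total degree is at most~$D_k$, where $D_0=D$ and $D_{k+1}=CD_k^2\log(2D_k)$. Points are weakly special, so the process stops after at most $r$ steps. We have $D_r\leq C(D\log2D)^{2^r}$, and the first assertion follows after enlarging~$C$.

Finally, let $W$ be a weakly special subvariety which contains a preperiodic point. Its constant coordinates are preperiodic. Choose a transcendence basis among the coordinates. Every other non-constant coordinate is linked to a member of this basis by a special curve. If one coordinate of a point on a special curve is preperiodic, then so is the other, because the orbit of the point lies on finitely many fibres and on finitely many special curves. Preperiodic points are therefore dense in~$W$.

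The Zariski closure of the preperiodic points of~$V$ is thus the union of some of the subvarieties constructed above. This proves the second assertion.
\end{proof}

\end{document}
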